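\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[textwidth=15cm,textheight=22cm,hmarginratio=1:1,vmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\diff}{\mathrm d}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ord}{\mathrm O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\dth}{\frac{\diff\theta}{2\pi}}

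\begin{document}

\title[Edge asymptotics in several real variables]
{Edge asymptotics for polynomial correlation kernels in several real variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a smooth, uniformly convex function on $\R^d$. We study the reproducing kernel of the polynomials of total degree at most $n$ in $L^2(e^{-mQ})$, as $m\to\infty$ with $n=\Ord(m)$. We show that, up to an error smaller than every power of $1/m$, the weighted kernel is the spectral function of a semiclassical pseudodifferential operator. The principal symbol is given explicitly by a family of extremal ellipses, and its Hamiltonian flow is periodic. We deduce soft edge universality in every dimension: at each boundary point of the droplet, the rescaled kernel converges to the kernel of the projection $\one(-\Delta+y_1\le0)$. We also obtain a Szeg\H o-type formula, valid to all orders, for the norms of the orthogonal polynomials. For $d=2$, these are results on the polyanalytic ensemble in which the degrees in $z$ and $\bar z$ grow together.
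\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
The dimension $d\ge1$ is fixed, $m$ is a positive integer, and $h=1/m$. We put $z\cdot w=\sum z_jw_j$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. On $\C^d$, the Wirtinger derivatives are $\partial_j,\bar\partial_j$ and Lebesgue measure is $\diff V$. Integrals in $\theta$ are over $[-\pi,\pi]$. A quantity is $\Ord(h^\infty)$ if it is $\Ord(h^K)$ for every $K$. For operators, $A\approx B$ means $\|A-B\|=\Ord(h^\infty)$. The Hilbert--Schmidt norm is $\|\cdot\|_2$.

We write $\Op_h$ for Weyl quantization, $\#$ for the Weyl product, and $S(w)$ for the symbols all of whose derivatives are $\Ord(w)$. The basic calculus of these operators is used as in \cite{ds,zworski}.

\subsection{Spaces of polynomials}
Throughout the paper, the \emph{weight} $Q$ satisfies
\begin{equation}\label{convex}
Q\in C^\infty(\R^d),\qquad \nabla^2Q\ge\lambda I\quad\text{for some }\lambda>0 .
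\end{equation}
Let $\Pol_n$ be the space of polynomials in $d$ variables of total degree at most $n$, and $\Hom_n$ the subspace of homogeneous polynomials of degree $n$. We give $\Pol_n$ the norm $\|\cdot\|_{mQ}$ of $L^2(\R^d,e^{-mQ}\diff x)$ and denote its reproducing kernel by $K_{mQ,n}$.

When $d=2$ we have
\[
\Pol_n=\operatorname{span}\{\bar z^rz^j\mid r+j\le n\}.
\]
Haimi \cite{haimi} studied polyanalytic polynomials whose degree in $\bar z$ stays bounded, and proved bulk universality in the bianalytic case. Among the problems he raised were the behaviour at the edge of the droplet, and the symmetric model in which both degrees grow subject to a bound on their sum. We treat that model, including its edge, in all dimensions.

\subsection{Determinantal point processes}
The \emph{correlation kernel}
\[
\bK_{m,n}(x,y):=K_{mQ,n}(x,y)e^{-\frac12mQ(x)-\frac12mQ(y)}
\]
is the kernel of the orthogonal projection $\Pi_n$ of $L^2(\R^d)$ onto $e^{-mQ/2}\Pol_n$. It defines a determinantal process of $\binom{n+d}d$ points, with intensity functions $\det[\bK_{m,n}(x_i,x_j)]$. For $d=1$ this is the eigenvalue process of a unitarily invariant Hermitian random matrix.

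\subsection{Extremal ellipses}
For $a\in\C^d$, set
\begin{equation}\label{Phi}
\Phi(a):=\min_{c\in\R^d}\int Q\big(c+ae^{i\theta}+\bar ae^{-i\theta}\big)\dth ,
\end{equation}
and let $c(a)$ be the minimizer. Define
\begin{equation}\label{kappa}
x(a):=c(a)+a+\bar a,\qquad
\xi(a):=\frac12\,\mathrm{p.v.}\!\int\nabla Q\big(x(e^{i\theta}a)\big)\cot\frac\theta2\,\dth ,
\end{equation}
and
\[
H(a):=a\cdot\partial\Phi(a).
\]
We show in Proposition \ref{geometry} that $\kappa:a\mapsto(x(a),\xi(a))$ is a diffeomorphism of $\C^d$ onto $\R^{2d}$. We use it to identify the two spaces, so that $H$ is also a function of $(x,\xi)$. This function is even and strictly convex in $\xi$, and its Hamiltonian flow is the rotation $a\mapsto e^{i\theta}a$. For $\tau>0$, the \emph{droplet} is
\[
\cS_\tau:=\{x\in\R^d\mid H(x,0)\le\tau\}.
\]
It is compact and has smooth boundary. For $Q=\frac12|x|^2$, one finds $H=\frac14|x|^2+|\xi|^2$.

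For $d=1$, \eqref{Phi} comes from the Mhaskar--Saff functional, which determines the support of the equilibrium measure \cite{st}. In several variables, extremal ellipses appear in the pluripotential theory of convex bodies; see Burns, Levenberg and Ma'u \cite{blm}.

\subsection{Earlier results}
For $d=1$, strong asymptotics and the Airy limit at the edge are known through the Riemann--Hilbert method \cite{bi,dkmvz,mcm}. For analytic polynomials in the plane, the bulk was treated by Ameur, Hedenmalm and Makarov \cite{ahm}. Hedenmalm and Wennman \cite{hw} obtained complete expansions of the orthogonal polynomials and edge universality. For weights on $\C^d$, see Berman \cite{berman} for the bulk, and Molag \cite{molag} for the edge when the weight factorizes or is rotationally symmetric.

On $\R^d$ with $d\ge2$, the normalized one-point function converges weakly to the pluripotential equilibrium measure, by Berman, Boucksom and Witt Nystr\"om \cite{bbw}. Bulk limits were found by Kro\'o and Lubinsky \cite{kl} for the ball and the simplex, and recently by Huang \cite{huang} for fixed measures on centrally symmetric convex bodies; see also the questions in \cite{boc}.

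The soft edge kernel below was introduced by Dean, Le Doussal, Majumdar and Schehr \cite{dlms} for trapped free fermions. It was derived rigorously for the harmonic oscillator, which corresponds to quadratic $Q$, by Hanin, Zelditch and Zhou \cite{hzz}. Deleporte and Lambert \cite{dl} proved that it is universal for Schr\"odinger operators. These works start from a given differential operator, and for a general weight no such operator is available. We know of no earlier soft edge limit, and no asymptotics to all orders, for a general class of weights on $\R^d$ with $d\ge2$.

\subsection{Main results}
Write $y=(y_1,y')\in\R\times\R^{d-1}$. The projection $\one(-\Delta+y_1\le0)$, where $\Delta=\sum\partial^2/\partial y_j^2$, has the kernel
\[
K^{\Ai}_d(y,z)=\int_{\R^{d-1}}\int_0^\infty\Ai(y_1+|\eta|^2+s)\Ai(z_1+|\eta|^2+s)\,e^{i\eta\cdot(y'-z')}\,\frac{\diff s\,\diff\eta}{(2\pi)^{d-1}} .
\]
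Each $x_0\in\partial\cS_\tau$ equals $c(a)+2a$ for a unique $a\in\R^d$, and $H(a)=\tau$. Put
\begin{equation}\label{Mdef}
M:=\int\nabla^2Q\big(c(a)+2a\cos\theta\big)(1+\cos\theta)\dth,\qquad\gamma:=(a\cdot Ma)^{1/6}.
\end{equation}
Let $L$ be any real matrix with $L^tML=\gamma^{-2}I$ and $L^tMa=\gamma^2(1,0,\dots,0)^t$. Such matrices exist and have the form $\gamma^{-1}M^{-1/2}O$ with $O$ orthogonal.

\begin{thm}\label{edgethm}
Assume \eqref{convex} and fix $0<\tau_0<T$. Then, as $m\to\infty$,
\[
\frac{|\det L|}{m^{2d/3}}\,\bK_{m,n}\Big(x_0+\frac{Ly}{m^{2/3}},\,x_0+\frac{Lz}{m^{2/3}}\Big)=K_d^{\Ai}(y,z)+\mathrm o(1),
\]
uniformly for $\tau_0\le n/m\le T$, for $x_0\in\partial\cS_{n/m}$, and for $y,z$ in compact subsets of $\R^d$.
\end{thm}

In particular, all intensity functions of the rescaled process converge to limits that do not depend on $Q$. The theorem follows from a description of the kernel that holds everywhere and to all orders.

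\begin{thm}\label{spectralthm}
Assume \eqref{convex} and fix $T>0$. There is a real symbol $H_h\sim\sum_{k\ge0}h^kH^{(k)}$ in $S(1)$, constant outside a fixed compact set, with the following properties. The leading term $H^{(0)}$ equals $H$ on $\{H\le T+1\}$ and exceeds $T+1$ elsewhere. Moreover,
\[
\bK_{m,n}(x,y)=\one\big(\Op_h(H_h)\le(n+\tfrac12)h\big)(x,y)+\Ord(h^\infty),
\]
uniformly for $0\le n\le Tm$ and $x,y\in\R^d$.
\end{thm}

The proof shows that every weighted orthogonal polynomial of degree $n\le Tm$ is an eigenfunction of $\Op_h(H_h)$ with eigenvalue $hn$, up to $\Ord(h^\infty)$. It also gives the norms.

\begin{thm}\label{normthm}
Assume \eqref{convex} and fix $T>0$. On $\{H\le T+1\}$ there is a smooth rotation invariant function $\varrho_h\sim\sum_{k\ge0}h^k\varrho^{(k)}$, with $\varrho^{(0)}=(\det[\partial_j\bar\partial_k\Phi])^{1/2}$, such that
\[
\min_{r\in\Pol_{n-1}}\|p+r\|_{mQ}^2=\big(1+\Ord(h^\infty)\big)\Big(\frac{2m}\pi\Big)^{d/2}\int_{\{H\le T+1\}}|p|^2\varrho_h\,e^{-m\Phi}\,\diff V ,
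\]
uniformly for $0\le n\le Tm$ and $p\in\Hom_n$.
\end{thm}

For $d=1$, $p=x^n$ and $n\asymp m$, Laplace's method turns this into the classical formula $2\pi a^{2n+1}e^{-m\Phi(a)}(1+\Ord(h))$, where $a>0$ solves $H(a)=n/m$. Finally, we record what Theorem \ref{spectralthm} gives away from the edge.

\begin{cor}\label{bulkcor}
Let $n/m\to\tau>0$. Outside any neighborhood of $\cS_\tau$, we have $\bK_{m,n}(x,x)=\Ord(h^\infty)$. If $x_0$ is an interior point of $\cS_\tau$, then locally uniformly in $y,z$,
\[
m^{-d}\,\bK_{m,n}\Big(x_0+\frac ym,x_0+\frac zm\Big)\to\frac1{(2\pi)^d}\int_{\{H(x_0,\xi)\le\tau\}}e^{i\xi\cdot(y-z)}\,\diff\xi .
\]
\end{cor}

For $d=2$, this is the Bessel kernel anticipated in \cite{haimi} precisely when the convex set $\{\xi\mid H(x_0,\xi)\le\tau\}$ is a disk.

The proofs rest on two relations: multiplication by $x_j$ raises the degree by at most one, and differentiation lowers it. In one variable, they lead to Freud's equations for the recurrence coefficients, and the usefulness of positivity for those equations is well known \cite{lq,magnus}. We first solve a multivariate version of these relations to all orders, using Toeplitz operators with the weight $\Phi$. We then compare the solution with the true polynomials through the operator $R$ that matches leading coefficients. The two relations make the commutators of $R$ with $x$ and with $\nabla Q$ almost orthogonal in the Hilbert--Schmidt sense. Convexity of $Q$ then forces both commutators to be small. A logarithmic test function, as in Moser's proof of the Harnack inequality \cite{moser}, supplies the a priori bound that starts this argument.

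\subsection{Further questions}
We do not treat non-convex weights, or spaces in which the degrees in $z$ and $\bar z$ are bounded separately. It would also be interesting to derive from Theorems \ref{spectralthm} and \ref{normthm} the law of the outermost point and a complete expansion of the free energy.

\section{The phase space of extremal ellipses}

For a smooth function $f$ on $\C^d$, its \emph{mode} $k$ is
\[
f^{[k]}(a):=\int f(e^{i\theta}a)e^{-ik\theta}\dth .
\]
Modes of forms and vector fields are defined in the same way by pull-back. We say that $f$ \emph{has modes $\le k$} if $f^{[l]}=0$ for $l>k$, and that $f$ is \emph{invariant} if $f=f^{[0]}$. Modes add under products and change sign under conjugation. Hence a real or purely imaginary object with modes $\le0$ is invariant.

Put
\[
q:=\nabla Q(x),\qquad b:=\tfrac12q+i\xi,\qquad\beta:=\partial\Phi .
\]
The equation for the minimizer $c(a)$ is $q^{[0]}=0$, and differentiation of \eqref{Phi} gives $\beta=q^{[-1]}$. Since $\mathrm{p.v.}\int e^{ik\theta}\cot\frac\theta2\dth=i\operatorname{sgn}k$, we have $b=\sum_{k<0}q^{[k]}$. Thus
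\begin{equation}\label{classicalmodes}
x\text{ has modes}\le1,\quad x^{[1]}=a;\qquad b\text{ has modes}\le-1,\quad b^{[-1]}=\beta .
\end{equation}

\begin{prop}\label{geometry}
\begin{enumerate}
\item $\Phi$ is smooth and invariant, and $\Phi-\lambda|a|^2$ is convex. The function $H$ is strictly increasing along rays from the origin, and $H\ge\lambda|a|^2$.
\item $\kappa$ is a diffeomorphism onto $\R^{2d}$, and
\[
\sigma:=\sum\diff b_j\wedge\diff x_j=i\sum\diff\xi_j\wedge\diff x_j=\sum\diff\beta_j\wedge\diff a_j .
\]
\item $H$ is even in $\xi$, $\partial_\xi^2H>0$, and the Hamiltonian flow of $H$ is the rotation.
\item $\xi(a)=0$ if and only if $a$ is real. At such a point, $\partial_xH=Ma$ and $\partial_\xi^2H=2M^{-1}$, with $M$ as in \eqref{Mdef}.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The mean of $|c+ae^{i\theta}+\bar ae^{-i\theta}|^2$ is $|c|^2+2|a|^2$. So the integral in \eqref{Phi}, minus $\lambda|a|^2$, is jointly convex in $(c,a)$ and uniformly convex in $c$. This gives smoothness of $c$ and the statement on $\Phi$. The rest follows from $H(sa)=\frac s2\frac{\diff}{\diff s}\Phi(sa)$.

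(2) The first two expressions for $\sigma$ agree because $\nabla^2Q$ is symmetric. So $\sigma$ is purely imaginary, and by \eqref{classicalmodes} it has modes $\le0$. It therefore equals its zero mode, which is $\sum\diff\beta_j\wedge\diff a_j=\bar\partial\partial\Phi$. This form is non-degenerate, so $\kappa$ is a local diffeomorphism.

We need an inequality. Let $X(\theta)=X_0+u\cos\theta+v\sin\theta$, and let $F(\theta)$ be smooth and periodic, with mean zero. Suppose that
\[
(F(\theta)-F(0))\cdot(X(\theta)-X(0))\ge\lambda|X(\theta)-X(0)|^2 .
\]
Since $X(\theta)-X(0)=(1-\cos\theta)(v\cot\frac\theta2-u)$, division by $1-\cos\theta$ and integration give
\begin{equation}\label{monotone}
u\cdot F(0)+v\cdot\mathrm{p.v.}\!\int F(\theta)\cot\frac\theta2\,\dth\ge\lambda\big(|u|^2+|v|^2\big).
\end{equation}
Take $X(\theta)=x(e^{i\theta}a)$ and $F=\nabla Q(X)$, so that $u=2\re a$ and $v=-2\im a$. We get $|\nabla Q(x)|+2|\xi|\ge2\lambda|a|$. Hence $\kappa$ is proper, so it is a covering of $\R^{2d}$, and thus a diffeomorphism.

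(3) We have $\kappa(\bar a)=(x(a),-\xi(a))$ and $H(\bar a)=H(a)$, so $H$ is even in $\xi$. The generator of the rotation has $\dot a=ia$ and $\dot\beta=-i\beta$. Contracting it with the last two expressions for $\sigma$ gives $\diff H=\dot x\cdot\diff\xi-\dot\xi\cdot\diff x$. These are Hamilton's equations. In particular,
\begin{equation}\label{Hxi}
\partial_\xi H=\dot x=-2\im a .
\end{equation}
Consider a non-zero tangent vector $\delta a$ with $\delta x=0$. Let $X(\theta)$ be the corresponding variation of $x(e^{i\theta}a)$, and let $F(\theta)=\nabla^2Q(x(e^{i\theta}a))X(\theta)$. Then $X(0)=F(0)=0$, and $F$ has mean zero. By \eqref{Hxi}, $v=\partial_\xi^2H\,\delta\xi$. Now \eqref{monotone} gives $2v\cdot\delta\xi\ge4\lambda|\delta a|^2>0$.

(4) The first claim follows from the formula for $\kappa(\bar a)$ and injectivity. Let $a$ be real and $\delta a=-iv/2$ with $v$ real. Since $c(\bar a)=c(a)$, we have $\delta c=0$, so the ellipse varies by $v\sin\theta$. Then $\delta x=0$, and \eqref{kappa} gives $\delta\xi=\frac12Mv$. By \eqref{Hxi}, $\partial_\xi^2H=2M^{-1}$. The rotation corresponds to $v=-2a$, so $\partial_xH=-\dot\xi=Ma$.
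\end{proof}

\section{Some estimates for weighted polynomials}\label{estimates}

From now on $T$ is fixed, $T_0:=3T+21$, and $m$ is large. We write $\Pi_{(t)}:=\Pi_{\lfloor tm\rfloor}$, and $x_*$ for the minimum point of $Q$.

\subsection{Reduction to weights of quadratic growth}
Expansion in products of Legendre polynomials gives
\[
|p(x)|\le(C\langle x\rangle)^{n+1}\|p\|_{L^2([-1,1]^d)},\qquad p\in\Pol_n .
\]
All convex functions $\widetilde Q$ that agree with $Q$ on a fixed ball containing this cube and a neighborhood of $x_*$ satisfy a common bound $\widetilde Q\ge4\delta|x|-C$, with $\delta>0$. So there is $r_0$, independent of $\widetilde Q$, such that
\begin{equation}\label{decay}
|p(x)|e^{-m\widetilde Q(x)/2}\le e^{-\delta m|x|}\|p\|_{m\widetilde Q},\qquad|x|\ge r_0,\quad n\le T_0m .
\end{equation}

Choose $r>r_0$ so large that $\{|x|<r\}$ contains this ball and all the ellipses with $H(a)\le T_0+1$. Let $\widetilde Q=\chi_1Q+C\varphi(|x|^2)$. Here $\chi_1\in C_c^\infty$ equals $1$ for $|x|\le r+1$, and $\varphi$ is smooth, convex, zero on $[0,r^2]$, strictly increasing afterwards, and affine near infinity. For large $C$, the weight $\widetilde Q$ satisfies \eqref{convex}.

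Replacing $Q$ by $\widetilde Q$ changes neither the set $\{H\le T_0+1\}$ nor $\Phi$, $\kappa$, $H$ on it. By \eqref{decay}, it changes the norm on $\Pol_n$ by a factor $1+\Ord(e^{-\delta'm})$ with $\delta'>0$. The correlation kernel of $\widetilde Q$ is bounded by a power of $m$, by \eqref{tempered} below and the Sobolev embedding. So the correlation kernel changes by $\Ord(h^\infty)$, uniformly on $\R^d\times\R^d$.

We may therefore assume that \emph{all derivatives of $Q$ of order at least two are bounded}. The weighted polynomials are then Schwartz functions, and \eqref{decay} gives
\begin{equation}\label{moments}
\|\langle x\rangle^k\Pi_{(T_0)}\|\le C_k .
\end{equation}

\subsection{The recurrence relations}
Let $\cH_n$ be the range of $\Pi_n-\Pi_{n-1}$. The weight has exponential moments, so $L^2(\R^d)=\bigoplus\cH_n$. Let $N$ be the operator that equals $hn$ on $\cH_n$. For an operator $A$ between graded spaces, its \emph{mode} $A^{[k]}$ is the part that raises the degree by exactly $k$.

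We use the letters $x_j$, $q_j$, $b_j$ also for the Weyl quantizations of these symbols. Thus $b_j=h\,\partial/\partial x_j+\frac12q_j$, and
\[
b_j(pe^{-mQ/2})=h\frac{\partial p}{\partial x_j}e^{-mQ/2},\qquad q_j=b_j+b_j^* .
\]
Consequently $b_j$ has only negative modes, $q_j^{[0]}=0$, and $q_j^{[-1]}=b_j^{[-1]}$. The symmetric operator $x_j$ has only the modes $-1,0,1$.

Let $\Lambda:\cH_n\to\Hom_n$ be the isomorphism that sends $pe^{-mQ/2}$ to the part of $p$ of degree $n$, written in the variable $a$. Then
\begin{equation}\label{leading}
\Lambda x_j^{[1]}=a_j\Lambda,\qquad\Lambda b_j^{[-1]}=h\partial_j\Lambda .
\end{equation}

The operator $b_j\Pi_n$ is a triangular part of $\Pi_nq_j\Pi_n$. By \eqref{moments}, it has norm at most $\|\Pi_nq_j\Pi_n\|_2=\Ord(h^{-d/2})$. Repeated use of $h\,\partial/\partial x_j=b_j-\frac12q_j$ and \eqref{moments} gives
\begin{equation}\label{tempered}
\|\langle hD\rangle^s\Pi_{(T_0)}\|\le h^{-C_s},\qquad s\ge0 .
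\end{equation}

\section{Construction of a model}\label{model}

\subsection{Toeplitz operators}
Let $\cF$ be the space of entire functions in $L^2(\C^d,e^{-m\Phi}\diff V)$. Since $\Phi$ is invariant, $\cF$ is the orthogonal sum of the spaces $\Hom_n$. Let $\cN$ equal $hn$ on $\Hom_n$, and put $E_t:=\one(\cN\le t)$.

For bounded $f$, the Toeplitz operator $\cT_f$ is multiplication by $f$ followed by projection to $\cF$. Its mode $k$ is $\cT_{f^{[k]}}$. For $f\in C_c^\infty$, the numbers $\sup|f^{[k]}|$ decay rapidly. Hence, if $\phi,\phi_1\in C_c^\infty(\R)$ and $\phi_1=1$ near $\supp\phi$, then
\begin{equation}\label{banded}
[\phi(\cN),\cT_f]=\Ord(h),\qquad\phi(\cN)\cT_f(1-\phi_1(\cN))\approx0 .
\end{equation}
Each estimate involves finitely many derivatives of $f$. In particular, $E_t\cT_f(1-E_{t'})\approx0$ for $t<t'$.

\begin{lem}\label{local}
Let $f$ be bounded and $t>0$. If $f$ vanishes near $\{H\le t\}$, then $fE_t\approx0$. If $f$ has compact support in $\{H<t\}$, then $f(1-E_t)\approx0$.
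\end{lem}

\begin{proof}
Let $\Omega=\{H\ge t+2\epsilon\}$ in the first case and $\Omega=\{H\le t-2\epsilon\}$ in the second, with $\epsilon>0$ so small that $f=0$ off $\Omega$. Different degrees are orthogonal over $\Omega$, so it suffices to consider $p\in\Hom_n$.

In the first case $n\le tm$. For a fixed $s<1$ close to $1$, Proposition \ref{geometry}(1) gives $\Phi(sa)\le\Phi(a)+2(t+\epsilon)\log s$ on $\Omega$. Hence
\[
\|p\|^2=s^{2n+2d}\int|p(a)|^2e^{-m\Phi(sa)}\diff V(a)\ge s^{2d-2\epsilon m}\int_\Omega|p|^2e^{-m\Phi}\diff V .
\]
In the second case $n>tm$. We take $s>1$, use $\Phi(sa)\le\Phi(a)+2(t-\epsilon)\log s$, and get the factor $s^{2\epsilon m}$ instead.
\end{proof}

We use the Toeplitz calculus of Ma and Marinescu on complete manifolds; see \cite[Theorem 7.5.1]{mmbook} or \cite[Section 5]{mm}. It applies to Euclidean $\C^d$ with the weight $\Phi$, because $[\partial_j\bar\partial_k\Phi]\ge\lambda I$. It states that there are bidifferential operators $C_k$, with $C_0(f,g)=fg$, such that
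\begin{equation}\label{product}
\cT_f\cT_g=\sum_{k<K}h^k\cT_{C_k(f,g)}+\Ord(h^K),\qquad\lim_{m\to\infty}\|\cT_f\|=\sup|f| ,
\end{equation}
for every $K$ and all smooth $f,g$ that are constant outside a compact set. By the Banach--Steinhaus theorem, for supports in a fixed compact set the error is controlled by finitely many derivatives of $f$ and $g$.

The second statement in \eqref{product} makes such expansions unique. So $f\star g:=\sum h^kC_k(f,g)$ is an associative product with unit $1$ on the formal series $C^\infty(\C^d)[[h]]$. It commutes with rotations, and $\overline{f\star g}=\bar g\star\bar f$.

Fix an invariant $\chi\in C_c^\infty(\C^d)$, with $0\le\chi\le1$ and $\chi=1$ near $\{H\le T_0\}$. For a formal series $f=\sum h^kf^{(k)}$, put
\[
\cT[f]:=\sum_{k\le K(h)}h^k\cT_{\chi f^{(k)}} .
\]
Here $K(h)\to\infty$ so slowly that this is an asymptotic sum for all the series under consideration. This operation respects linear relations, adjoints and modes exactly. With $E:=E_{T_0}$, Lemma \ref{local} gives
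\begin{equation}\label{homom}
\cT[f]\cT[g]E\approx\cT[f\star g]E,\qquad\cT[1]E\approx E .
\end{equation}
The same holds with $E$ on the left.

\begin{lem}\label{starlemma}
We have $\cT[a_j]E\approx a_jE$ and $\cT[\beta_j]E\approx h\partial_jE$. Moreover,
\begin{equation}\label{rightmult}
f\star a_j=fa_j,\qquad f\star\beta_j=f\beta_j-h\partial_jf,\qquad C_1(f,g)=-\sum\Phi^{\bar kj}\partial_jf\,\bar\partial_kg ,
\end{equation}
where $\sum_k\Phi^{\bar kj}\partial_i\bar\partial_k\Phi=\delta_{ij}$.
\end{lem}

\begin{proof}
For $f\in C_c^\infty$, the identities $\cT_fa_j=\cT_{fa_j}$ and $\cT_f\,h\partial_j=\cT_{f\beta_j-h\partial_jf}$ hold on polynomials; the second is an integration by parts. Taking $f=\chi$ and using Lemma \ref{local}, we get the first two claims.

Next, $\cT[f]E\approx0$ implies that $f=0$ on $\{H<T_0\}$. Indeed, for $\psi\in C_c^\infty(\{H<T_0\})$, Lemma \ref{local} gives $\cT[f]\cT_\psi\approx\cT[f]E\cT_\psi\approx0$, so $f\star\psi=0$. Together with \eqref{homom} and the two identities above, this proves the first two formulas in \eqref{rightmult} on $\{H<T_0\}$. They hold everywhere, since $T_0$ can be any number in this argument.

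Associativity now gives $C_1(f,ga_j)=C_1(f,g)a_j$ and $C_1(f,g\beta_j)=C_1(f,g)\beta_j-g\partial_jf$. So the differential operator $C_1(f,\cdot)+\sum\Phi^{\bar kj}\partial_jf\,\bar\partial_k$ commutes with all $a_j$ and $\beta_j$. Their differentials span the complexified cotangent space, so this operator has order zero. It annihilates $1$, so it vanishes.
\end{proof}

We call a system of formal series $(\mathsf y,\mathsf z)$ \emph{canonical} if
\[
[\mathsf y_i,\mathsf y_j]=[\mathsf z_i,\mathsf z_j]=0,\qquad[\mathsf z_i,\mathsf y_j]=h\delta_{ij}.
\]
By \eqref{rightmult}, $(a,\beta)$ is canonical for $\star$. The system $(x,b)$ is canonical for $\#$. By Proposition \ref{geometry}(2), both products therefore satisfy $[f,g]=h\{f,g\}+\Ord(h^2)$ with the same bracket, namely the Poisson bracket of $\sigma$. We also note that $\sum a_j\star\beta_j=H-hd$, so
\begin{equation}\label{number}
\cT[H-hd]E\approx\cN E .
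\end{equation}

\subsection{A formal solution of the recurrence relations}
We now extend \eqref{classicalmodes} to all orders.

\begin{prop}\label{formal}
There is a series of differential operators $\Theta=1+hD_1+h^2D_2+\cdots$ such that
\[
\Theta(f\#g)=\Theta f\star\Theta g,\qquad\Theta\bar f=\overline{\Theta f},
\]
and such that $\Theta x$ has modes $\le1$ and $\Theta b$ has modes $\le-1$. Moreover, there is an invariant series $g$ with
\begin{equation}\label{gauge}
(\Theta x_j)^{[1]}=g\star a_j\star g^{-1},\qquad(\Theta b_j)^{[-1]}=g\star\beta_j\star g^{-1},
\end{equation}
and $|g^{(0)}|^2$ is a positive constant times $(\det[\partial_j\bar\partial_k\Phi])^{1/2}$.
\end{prop}

\begin{proof}
\emph{Step 1: a first isomorphism.} On a symplectic manifold with vanishing second de Rham cohomology, any two differential star products with the same bracket are equivalent by a series of differential operators \cite{gr}. Let $\Theta$ be such an equivalence. For any operator $A$, put $A'f:=\overline{A\bar f}$. Then $\Theta'$ is another equivalence, so $\Theta^{-1}\Theta'=\exp D$ for a derivation $D=\Ord(h)$, and $D'=-D$. After replacing $\Theta$ by $\Theta\exp(D/2)$, we have $\Theta'=\Theta$.

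\emph{Step 2: a variation formula.} Let $(y,z)$ be either $(x,b)$ or $(a,\beta)$. Let $Z$ be a complex vector field, and put $u=Zy$, $w=Zz$. From $\diff f=\sum_i\{z_i,f\}\diff y_i+\{f,y_i\}\diff z_i$ we obtain
\begin{multline}\label{lie}
\mathcal L_Z\sigma=\sum_{i,j}\Big[\tfrac12\big(\{z_i,w_j\}+\{w_i,z_j\}\big)\diff y_i\wedge\diff y_j
+\big(\{w_j,y_i\}+\{z_j,u_i\}\big)\diff z_i\wedge\diff y_j\\
+\tfrac12\big(\{u_i,y_j\}+\{y_i,u_j\}\big)\diff z_i\wedge\diff z_j\Big].
\end{multline}
Let $(\mathsf y,\mathsf z)$ be a canonical system with leading terms $(y,z)$, and let $k\ge1$. Put $\tilde{\mathsf y}=\mathsf y+h^ku$ and $\tilde{\mathsf z}=\mathsf z+h^kw$. The three expressions in parentheses in \eqref{lie} are the coefficients of $h^{k+1}$ in $[\tilde{\mathsf z}_i,\tilde{\mathsf z}_j]$, $[\tilde{\mathsf z}_j,\tilde{\mathsf y}_i]$ and $[\tilde{\mathsf y}_i,\tilde{\mathsf y}_j]$. These coefficients depend only on $\tilde{\mathsf y},\tilde{\mathsf z}$ modulo $h^{k+1}$.

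\emph{Step 3: the mode conditions.} Suppose that $\mathsf x=\Theta x$ and $\mathsf b=\Theta b$ satisfy them modulo $h^k$. For $k=1$ this is \eqref{classicalmodes}. Put
\[
u=u_0-\sum_{|l|\ge2}(\mathsf x^{(k)})^{[l]},
\]
where $u_0$ is real and invariant. Since the zero mode of $\nabla^2Q(x)$ is positive definite, we can choose $u_0$ so that the zero mode of $F:=\re\mathsf b^{(k)}+\frac12\nabla^2Q(x)u$ vanishes. Then $F$ is the real part of $2\sum_{l<0}F^{[l]}$. So there is a real $v$ for which $\mathsf b^{(k)}+w$ has modes $\le-1$, where $w:=\frac12\nabla^2Q(x)u+iv$.

Let $Z$ be the real vector field with $Zx=u$ and $Z\xi=v$; then $Zb=w$. The series $\mathsf x+h^ku$ and $\mathsf b+h^kw$ satisfy the mode conditions modulo $h^{k+1}$. By Step 2, the three expressions in \eqref{lie} have modes $\le-2$, $\le0$ and $\le2$. The forms that multiply them have modes $\le2$, $\le0$ and $\le-2$. So $\mathcal L_Z\sigma$ has modes $\le0$. It is purely imaginary, hence invariant.

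It follows that $Z-Z^{[0]}$ preserves $\sigma$, so it equals $\{f,\cdot\}$ for a purely imaginary function $f$. The invariant field $Z^{[0]}$ preserves modes. Therefore $\exp(h^{k-1}[f,\cdot]_\star)\Theta$ satisfies the mode conditions modulo $h^{k+1}$. It agrees with $\Theta$ modulo $h^k$ and still commutes with conjugation. Induction on $k$ gives $\Theta$.

\emph{Step 4: the series $g$.} Taking top modes in the commutation relations, we see that $(\mathsf x^{[1]},\mathsf b^{[-1]})$ is canonical. Suppose that \eqref{gauge} holds modulo $h^k$ for some invariant $g$; for $k=1$, take $g=1$. Let $h^ku$ and $h^kw$ be the leading terms of the two differences. The complex vector field with $Za=u$ and $Z\beta=w$ is invariant. Both sides of \eqref{gauge} are canonical, so Step 2 gives $\mathcal L_Z\sigma=0$. Hence $Z=\{f,\cdot\}$, and by averaging we may take $f$ invariant. Replacing $g$ by $e^{h^{k-1}f}\star g$ gives \eqref{gauge} modulo $h^{k+1}$. In the limit we obtain $g$, with $g^{(0)}=e^{f_1}$, where $f_1$ is the function from the step $k=1$.

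\emph{Step 5: the leading term of $g$.} Put $\Delta_\Phi=\sum\Phi^{\bar kj}\partial_j\bar\partial_k$ and $\mathcal D=\log\det[\partial_j\bar\partial_k\Phi]$. The first order term of $\#$ is antisymmetric. So \eqref{rightmult} and the identity $\Theta(f\#g)=\Theta f\star\Theta g$ show that $D_1=Z-\frac12\Delta_\Phi$ for a real vector field $Z$. Since $\Delta_\Phi$ is invariant, $Zx$ has modes $\le1$ and $Zb$ has modes $\le-1$.

We claim that $Z$ is invariant. Subtracting a real invariant field, we may assume that $(Zx)^{[1]}=0$. Then $Zx$ is invariant, and $(\nabla^2Q(x))^{[0]}Zx=2\re(Zb)^{[0]}=0$. So $Zx=0$. Then $Zb=iZ\xi$ is imaginary with negative modes, so it vanishes as well. This proves the claim.

We have $\Delta_\Phi a_j=0$ and $\Delta_\Phi\beta_j=\partial_j\mathcal D$. So the terms of order $h$ in \eqref{gauge} read $Za_j=\{f_1,a_j\}$ and $Z\beta_j=\{f_1,\beta_j\}+\frac12\partial_j\mathcal D$. That is,
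\[
Z=\sum\Phi^{\bar kj}\Big(\bar\partial_kf_1\,\partial_j+\partial_j\big(\tfrac12\mathcal D-f_1\big)\bar\partial_k\Big).
\]
Since $Z$ is real, $\partial(f_1+\bar f_1-\frac12\mathcal D)=0$. Thus $|g^{(0)}|^2$ is a constant times $e^{\mathcal D/2}$.
\end{proof}

\section{Comparison with the model}\label{comparison}

Put
\[
X_j:=\cT[\Theta x_j],\qquad B_j:=\cT[\Theta b_j],\qquad P_j:=B_j+B_j^*=\cT[\Theta q_j],\qquad G:=\cT[g].
\]
The operator $X_j$ is self-adjoint with modes $-1,0,1$, and $B_j$ has only negative modes. The operator $G$ preserves degrees and, by \eqref{homom}, has a uniformly bounded inverse on the range of $E$. On that range, \eqref{gauge} and Lemma \ref{starlemma} give
\begin{equation}\label{topmodes}
X_j^{[1]}\approx Ga_jG^{-1},\qquad P_j^{[-1]}=B_j^{[-1]}\approx G\,h\partial_j\,G^{-1}.
\end{equation}

For $n\le T_0m$, define $R_n:=c_hG\Lambda:\cH_n\to\Hom_n$, where $c_h>0$ is chosen so that $\|R_0\|=1$. By \eqref{leading}, we have the exact relations
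\begin{equation}\label{exact}
Ga_jG^{-1}R_n=R_{n+1}x_j^{[1]},\qquad G\,h\partial_j\,G^{-1}R_n=R_{n-1}b_j^{[-1]} .
\end{equation}
Let $R:=\bigoplus_{n\le(T+6)m}R_n$, extended by zero to all of $L^2(\R^d)$. The aim of this section is the following result.

\begin{thm}\label{intertwine}
Let $t<T+6$. Then $R^*R\,\Pi_{(t)}\approx\Pi_{(t)}$, and
\begin{equation}\label{intertwining}
E_t\,\cT[\Theta f]\,R\approx E_t\,R\,\Op_h(f)
\end{equation}
whenever $f$ is a polynomial of degree at most one on $\R^{2d}$, or $f\in C_c^\infty(\R^{2d})$.
\end{thm}

\subsection{The use of convexity}
Consider operators $S:L^2(\R^d)\to\cF$ with $S=ES\Pi_{(T_0)}$. We write $Su=\int S(y)u(y)\,\diff y$ with $S(y)\in\cF$, so that $\|S\|_2^2=\int\|S(y)\|^2\diff y$. Put
\[
Y_j(S):=X_jS-Sx_j,\qquad W_j(S):=P_jS-Sq_j .
\]
By \eqref{moments}, these have Hilbert--Schmidt norm $\Ord(\|S\|_2)$. We regard $Y(S)$ and $W(S)$ as functions of $y$ with values in $\cF^d$, and use the corresponding inner product.

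\begin{lem}\label{positivity}
There are uniformly bounded self-adjoint operators $\mathsf A(y)\ge\lambda/2$ on $\cF^d$ such that
\[
\|W(S)-\mathsf A\,Y(S)\|_2=\Ord(h^\infty)\|S\|_2 .
\]
The entries of $\mathsf A(y)$ satisfy \eqref{banded}, uniformly in $y\in\R^d$.
\end{lem}

\begin{proof}
Let $A(x,y):=\int_0^1\nabla^2Q(y+s(x-y))\,\diff s\ge\lambda I$. The functions $A(\cdot,y)$ form a bounded set in $C^\infty(\R^d)$. Put
\[
\mathsf A_{jk}(y):=\cT[\Theta A_{jk}(\cdot,y)]+\lambda\delta_{jk}(I-\cT_\chi).
\]
This is the Toeplitz operator of a real symmetric matrix that is $\ge\lambda-\Ord(h)$.

The Weyl product of functions of $x$ is their ordinary product. So
\[
q_j(x)-q_j(y)=\sum_kA_{jk}(x,y)\#(x_k-y_k).
\]
Applying $\Theta$, \eqref{homom} and Lemma \ref{local}, we get
\[
(P_j-q_j(y))E=\sum_k\mathsf A_{jk}(y)(X_k-y_k)E+\Ord(h^\infty\langle y\rangle).
\]
Apply this to $S(y)$ and integrate in $y$. The factor $\langle y\rangle$ is harmless, since $\|S\langle x\rangle\|_2\le C\|S\|_2$ by \eqref{moments}.
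\end{proof}

If $S$ preserves degrees, then $Y(S)$ has only the modes $-1,0,1$, while $W(S)$ has no zero mode. Hence
\begin{equation}\label{twomodes}
\langle Y(S),W(S)\rangle=\langle Y(S)^{[1]},W(S)^{[1]}\rangle+\langle Y(S)^{[-1]},W(S)^{[-1]}\rangle .
\end{equation}

\subsection{An a priori bound}
At this stage $R_n$ could be exponentially large in $m$, which would make the errors $\Ord(h^\infty)$ useless. We first exclude this.

\begin{lem}\label{harnack}
We have $\|R\|_2\le h^{-C}$ for some constant $C$.
\end{lem}

\begin{proof}
Put $\nu_n=\dim\Hom_n$ and $r_n^2=\|R_n\|_2^2/\nu_n$, so that $r_0=1$. Let $S=\bigoplus w_nR_n$, where the $w_n$ are real and vanish for $n\ge T_0m-2$. Consider the maps
\[
\mathfrak a_j(S)=Ga_jG^{-1}S-Sx_j^{[1]},\qquad\mathfrak d_j(S)=G\,h\partial_j\,G^{-1}S-Sb_j^{[-1]},
\]
and their adjoints for the Hilbert--Schmidt inner product. By \eqref{topmodes}, up to errors $\Ord(h^\infty)\|S\|_2$,
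\[
Y_j(S)^{[1]}=\mathfrak a_jS,\quad Y_j(S)^{[-1]}=\mathfrak a_j^*S,\quad W_j(S)^{[-1]}=\mathfrak d_jS,\quad W_j(S)^{[1]}=\mathfrak d_j^*S .
\]
So \eqref{twomodes} and Lemma \ref{positivity} give
\[
\re\sum_j\big\langle(\mathfrak d_j\mathfrak a_j+\mathfrak a_j\mathfrak d_j)S,S\big\rangle\ge-\Ord(h^\infty)\|S\|_2^2 .
\]
On $\Hom_n$ we have $\sum a_j\partial_j=n$ and $\sum\partial_ja_j=n+d$. Hence, by \eqref{exact},
\[
\sum_j\mathfrak d_j\mathfrak a_jS=\sum_j\mathfrak a_j\mathfrak d_jS=h\bigoplus_n\big[(n+d)(w_n-w_{n+1})+n(w_n-w_{n-1})\big]R_n .
\]
Put $e_n=(n+d)\nu_n=(n+1)\nu_{n+1}\asymp(n+1)^d$. Summation by parts yields
\[
\sum_ne_n(w_n-w_{n+1})(w_nr_n^2-w_{n+1}r_{n+1}^2)\ge-\Ord(h^\infty)\sum_n\nu_nw_n^2r_n^2 .
\]
Now take $w_n=\phi_n/r_n$ with $0\le\phi_n\le1$, and put $s_n=\log(r_{n+1}/r_n)$. The inequality becomes
\[
\sum_ne_n\phi_n\phi_{n+1}(2\cosh s_n-2)\le\sum_ne_n(\phi_n-\phi_{n+1})^2+\Ord(h^\infty).
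\]
For $1\le k\le(T+6)m$, let $\phi_n=1$ for $n\le2k$, and let $\phi_n$ decrease linearly to zero at $n=3k$. The right side is $\Ord(k^{d-1})$. Since $2\cosh s-2\ge s^2$, we get
\[
\sum_{k-1\le n<2k}s_n^2\le C/k,\qquad\text{and so}\qquad\sum_{k-1\le n<2k}|s_n|\le C .
\]
Summing over dyadic $k$ gives $r_n\le(n+1)^C$ for $n\le(T+6)m$.
\end{proof}

\subsection{Proof of Theorem \ref{intertwine}}
\emph{Step 1: linear symbols.} Write $Y=Y(R)$ and $W=W(R)$. Let $\phi,\phi_1\in C_c^\infty((-\infty,T+6))$ take values in $[0,1]$, with $\phi_1=1$ near $\supp\phi$. We abbreviate $\phi(\cN)$ to $\phi$.

By \eqref{topmodes}, \eqref{exact} and Lemma \ref{harnack}, both $\phi Y^{[1]}$ and $\phi W^{[-1]}$ are $\Ord(h^\infty)$. So the orthogonality in \eqref{twomodes}, applied to $S=\phi R$ with the cut-off kept on the left of $Y$ and $W$, gives
\[
\langle\phi Y,\phi W\rangle=\langle\phi Y^{[1]},\phi W^{[1]}\rangle+\langle\phi Y^{[-1]},\phi W^{[-1]}\rangle=\Ord(h^\infty).
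\]
Here we used only that $\phi$ preserves degrees, that $Y$ has the modes $-1,0,1$, and that $W^{[0]}=0$. On the other hand, Lemma \ref{positivity} and \eqref{banded} give
\begin{equation}\label{WAY}
\phi W=\mathsf A\,\phi Y+[\phi,\mathsf A]\,\phi_1Y+\Ord(h^\infty).
\end{equation}
Since $\mathsf A\ge\lambda/2$ and $[\phi,\mathsf A]=\Ord(h)$, it follows that
\[
\|\phi Y\|_2^2\le Ch\|\phi_1Y\|_2^2+\Ord(h^\infty).
\]
We iterate this along a nested sequence of cut-offs and use $\|Y\|_2\le h^{-C}$ at the last step. This gives $\|\phi Y\|_2=\Ord(h^\infty)$ for every $\phi$. By \eqref{WAY}, the same holds for $\phi W$.

Now $W_j=(B_jR-Rb_j)+(B_j^*R-Rb_j^*)$. The first term has only negative modes, and the second only positive modes. So each of them is $\Ord(h^\infty)$ after multiplication by $\phi$. As $\xi_j=(b_j-\bar b_j)/2i$, this proves \eqref{intertwining} for $f=x_j$ and $f=\xi_j$. For $f=1$ it follows from \eqref{homom}.

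\emph{Step 2: $R$ is almost isometric.} Let $1\le n\le tm$. The modes $-1$ and $1$ of the estimate for $W$ give
\[
B_j^{[-1]}R_n\approx R_{n-1}b_j^{[-1]},\qquad R_{n-1}^*B_j^{[-1]}\approx b_j^{[-1]}R_n^* .
\]
Therefore $R_{n-1}^*R_{n-1}b_j^{[-1]}\approx b_j^{[-1]}R_n^*R_n$, uniformly in $n$. Let $u$ be a unit eigenvector of $R_n^*R_n$. By \eqref{leading}, $\sum x_j^{[1]}b_j^{[-1]}u=hnu$. So $\|b_j^{[-1]}u\|\ge h/C$ for some $j$. It follows that the eigenvalue of $u$ lies within $\Ord(h^\infty)$ of the spectrum of $R_{n-1}^*R_{n-1}$. Since $R_0^*R_0=1$ and there are $\Ord(1/h)$ steps, we get $R_n^*R_n\approx I$.

\emph{Step 3: general symbols.} Let $\ell$ be a real linear form on $\R^{2d}$. Then $\Op_h(e^{is\ell})=e^{is\Op_h(\ell)}$, and $\partial_se^{is\ell}=i\,e^{is\ell}\#\ell$. Fix $K$. Let $U_s$ be the Toeplitz operator of $\chi\,\Theta e^{is\ell}$, with the series truncated after order $K$. Let $t<t'<T+6$. By \eqref{product}, \eqref{banded} and Lemma \ref{local}, for $0\le s\le1$,
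\[
E_t\,\partial_sU_s=iE_tU_sE_{t'}\cT[\Theta\ell]+\Ord(h^K\langle\ell\rangle^{C_K}),\qquad E_tU_s=E_tU_sE_{t'}+\Ord(h^K\langle\ell\rangle^{C_K}).
\]
By Step 1, Lemma \ref{harnack} and \eqref{tempered}, it follows that
\[
\partial_s\big(E_tU_sR\,e^{i(1-s)\Op_h(\ell)}\big)=\Ord(h^{K-C}\langle\ell\rangle^{C_K}),
\]
with $C$ independent of $K$. Integrate over $0\le s\le1$, and then in $\ell$ against the Fourier transform of $f\in C_c^\infty$. This gives \eqref{intertwining} with error $\Ord(h^{K-C})$, and $K$ is arbitrary. \qed

\section{The kernel as a spectral function}

\begin{proof}[Proof of Theorem \ref{normthm}]
The minimum in the theorem equals $\|\Lambda^{-1}p\|^2$. By Theorem \ref{intertwine} and \eqref{homom}, up to factors $1+\Ord(h^\infty)$ this is
\[
c_h^2\|Gp\|^2=c_h^2\big\langle\cT[\bar g\star g]p,p\big\rangle .
\]
By Lemma \ref{local}, we may restrict the last integral to $\{H\le T+1\}$. The leading term of $\bar g\star g$ is given by Proposition \ref{formal}.

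It remains to find $c_h$, for which we take $p=1$. We have $\Phi(a)=Q(x_*)+\bar a\cdot\nabla^2Q(x_*)a+\Ord(|a|^3)$. By Laplace's method, the ratio of $\int e^{-mQ}\diff x$ to $\int\chi\varrho^{(0)}e^{-m\Phi}\diff V$ is asymptotic to $(2m/\pi)^{d/2}$. The same method shows that $h^{d/2}c_h^2$ has a complete expansion in powers of $h$, which we absorb into $\varrho_h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectralthm}]
The formal series $\Theta^{-1}(H-hd)$ is real and has leading term $H$. Replace the leading term by $H^{(0)}=\vartheta(H)$, where $\vartheta$ is smooth and non-decreasing, equals the identity on $(-\infty,T+7]$, and is constant near $+\infty$. Cut off the other terms outside a neighborhood of $\{H\le T+7\}$. Let $H_h$ be an asymptotic sum of the result, and put
\[
\widehat H:=\Op_h(H_h),\qquad J_n:=\one\big(\widehat H\le(n+\tfrac12)h\big),\qquad J:=\one(\widehat H\le T+1).
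\]

We record some standard facts. First, $\widehat H$ is a constant larger than $T+1$ plus an operator with compactly supported symbol. Hence
\begin{equation}\label{Jsmooth}
\|\langle hD\rangle^sJ\|\le C_s .
\end{equation}
Second, let $\phi\in C_c^\infty((-\infty,T+6))$. Then $\phi(\widehat H)$ is pseudodifferential \cite[Chapter 8]{ds}. Its symbol is $\Ord(h^\infty)$ away from $\supp\phi(H)$, and $1+\Ord(h^\infty)$ in the interior of $\{\phi(H)=1\}$. In particular,
\begin{equation}\label{Jlocal}
J\approx\Op_h(f)J
\end{equation}
for a fixed real $f\in C_c^\infty(\{H<T+2\})$.

\emph{Step 1: the polynomials are quasimodes.} Let $t<T+6$. Since $\Theta$ is local, \eqref{number} and Lemma \ref{local} give $E_t\cT[\Theta H_h]\approx E_t\cN$. We apply \eqref{intertwining} to the terms of $H_h$, and use $\cN R=RN$ and $E_tR=R\Pi_{(t)}$. This gives $R\Pi_{(t)}(\widehat H-N)\approx0$. As $R$ is almost isometric, taking adjoints yields
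\begin{equation}\label{quasimode}
(\widehat H-N)\Pi_{(t)}\approx0 .
\end{equation}

\emph{Step 2: there are no other eigenfunctions.} Put $\Pi=\Pi_{(T+5)}$ and $\Pi'=\Pi_{(T+4)}$. We claim that
\begin{equation}\label{complete}
(1-\Pi)J\approx0 .
\end{equation}
For linear $\ell$, \eqref{intertwining} and \eqref{banded} give
\[
R\Pi'\Op_h(\ell)(1-\Pi)\approx E_{T+4}\cT[\Theta\ell](1-E_{T+5})R\approx0 .
\]
Hence $(1-\Pi)\Op_h(\ell)\Pi'\approx0$.

Let $\psi$ be the unit vector proportional to $e^{-mQ/2}$. After the rescaling $x=x_*+\sqrt h\,y$ it is bounded in Schwartz space, so it is a coherent state at $\rho_*=(x_*,0)=\kappa(0)$. Let $\psi_\rho$ be its translate in phase space by $\rho-\rho_*$. Put $\Omega=\{H\le T+3\}$.

Choose $\phi$ supported in $(-\infty,T+4)$ and equal to $1$ near $[0,T+3]$. Then $\psi_\rho=\phi(\widehat H)\psi_\rho+\Ord(h^\infty)$, uniformly for $\rho\in\Omega$. By \eqref{quasimode}, $(\Pi-\Pi')\phi(\widehat H)\approx0$. So $\Pi\psi_\rho=\Pi'\psi_\rho+\Ord(h^\infty)$ on $\Omega$.

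Each first derivative of $\psi_\rho$ in $\rho$ has the form $\frac ih(\Op_h(\ell)+s)\psi_\rho$, with $\ell$ real linear and $s$ real. The corresponding derivative of $\|\Pi\psi_\rho\|^2$ is
\[
-\frac2h\im\big\langle\psi_\rho,(1-\Pi)\Op_h(\ell)\Pi\psi_\rho\big\rangle=\Ord(h^\infty),\qquad\rho\in\Omega ,
\]
where we also used \eqref{moments} and \eqref{tempered}. Now $\Pi\psi_{\rho_*}=\psi_{\rho_*}$, and $\Omega$ is star-shaped in the variable $a$. Therefore $(1-\Pi)\psi_\rho=\Ord(h^\infty)$ on $\Omega$.

For $\rho\notin\Omega$, we have $\Op_h(f)\psi_\rho=\Ord(h^K\langle\rho\rangle^{-K})$ for every $K$. The resolution of the identity
\[
u=(2\pi h)^{-d}\int\langle u,\psi_\rho\rangle\psi_\rho\,\diff\rho
\]
then gives $(1-\Pi)\Op_h(f)\approx0$. With \eqref{Jlocal}, this proves \eqref{complete}.

\emph{Step 3: conclusion.} Let $n\le Tm$. The number $(n+\frac12)h$ is at distance at least $h/2$ from every eigenvalue of $N$. So \eqref{quasimode} gives $(1-J_n)\Pi_n\approx0$ and $J_n(\Pi-\Pi_n)\approx0$. By \eqref{complete}, $J_n(1-\Pi)\approx0$. Hence $J_n\approx\Pi_n$.

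By \eqref{tempered} and \eqref{Jsmooth}, the norm of $\langle D\rangle^s(J_n-\Pi_n)\langle D\rangle^s$ is bounded by a power of $m$ for every $s$. By interpolation, it is $\Ord(h^\infty)$ for every $s$. The Sobolev embedding gives the uniform estimate for the kernels.
\end{proof}

\section{Local blow-up at the edge and in the bulk}

\begin{proof}[Proof of Theorem \ref{edgethm}]
By compactness, it suffices to consider sequences along which $\tau=n/m$, $x_0$ and $L$ converge. By Theorem \ref{spectralthm}, we may replace $\bK_{m,n}$ by the kernel of $J_n$.

Put $\epsilon=h^{1/3}$. The change of variables $x=x_0+\epsilon^2Ly$ transforms $J_n$ unitarily into $\one(A_\epsilon\le0)$, where $A_\epsilon=\Op_1(p_\epsilon)$ and
\[
p_\epsilon(y,\eta)=\epsilon^{-2}\Big(H_h\big(x_0+\epsilon^2Ly,\ \epsilon(L^t)^{-1}\eta\big)-\tau-\tfrac h2\Big).
\]
We must show that the kernel of $\one(A_\epsilon\le0)$ converges locally uniformly to $K_d^{\Ai}$.

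\emph{Step 1: weak convergence.} The function $H^{(0)}$ is even in $\xi$, its derivatives are bounded, and $H^{(0)}(x_0,0)=\tau$. So the symbols $p_\epsilon$ are bounded in $S(\langle(y,\eta)\rangle^2)$. By Proposition \ref{geometry}(4) and the choice of $L$, they converge in $C^\infty_{\rm loc}$ to
\[
Ma\cdot Ly+\eta\cdot(L^tML)^{-1}\eta=\gamma^2(y_1+|\eta|^2).
\]
Hence $A_\epsilon u\to Au$ in $L^2$ for all Schwartz functions $u$, where $A=\gamma^2(-\Delta+y_1)$.

A Fourier multiplier with a cubic phase conjugates $A$ to $\gamma^2y_1$ and preserves Schwartz space. So Schwartz space is a core for $A$, and $A$ has no eigenvalues. It follows that $A_\epsilon\to A$ in the strong resolvent sense \cite[Theorem VIII.25]{rs}. The spectral measures then converge weakly, and thus $\one(A_\epsilon\le0)\to\one(A\le0)$ weakly.

\emph{Step 2: local regularity.} We claim that for every $\psi\in C_c^\infty(\R^d)$ and every multi-index $\alpha$,
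\begin{equation}\label{regularity}
\|\psi(y)D^\alpha\one(A_\epsilon\le0)\|\le C_{\psi,\alpha}.
\end{equation}
For integers $l\ge0$, put
\[
I_l=\one(-l-1<A_\epsilon\le-l),\qquad w=p_\epsilon+l+i,\qquad\mu(\eta)=1+l+\min(|\eta|^2,\epsilon^{-2}).
\]
Then $\mu$ is an order function, uniformly in $\epsilon$ and $l$.

By Proposition \ref{geometry}(3), $H^{(0)}(x_0,\xi)-\tau\ge\delta\min(|\xi|^2,1)$ for some $\delta>0$. So $\re w\ge\delta'\mu-C\langle y\rangle$ with $\delta'>0$, and also $|w|\ge1$. By evenness, $|\partial_\xi H^{(0)}|\le C\min(|\xi|,1)$. Altogether,
\begin{equation}\label{wbounds}
|w|\ge\frac\mu{C\langle y\rangle},\qquad\nabla w\in S(\mu^{1/2}),
\end{equation}
uniformly in $\epsilon$ and $l$.

Let $\Sigma^k$ consist of the symbols, depending on $\epsilon$ and $l$, that are bounded in $S(\langle y\rangle^{-K}\mu^{k/2})$ for every $K$. We show by induction on $k$ that $\Op_1(e)I_l$ is uniformly bounded for each $e\in\Sigma^k$. For $k\le0$ this is the Calder\'on--Vaillancourt theorem.

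Let $e\in\Sigma^k$. By \eqref{wbounds}, $e/w\in\Sigma^{k-2}$. The difference between a Weyl product and the ordinary product is a continuous bilinear expression in the gradients of the factors. So $e':=e-(e/w)\#w\in\Sigma^{k-1}$. We have
\[
\Op_1(e)I_l=\Op_1(e/w)I_l\,(A_\epsilon+l+i)I_l+\Op_1(e')I_l ,
\]
and $\|(A_\epsilon+l+i)I_l\|\le\sqrt2$. This completes the induction.

Let $\zeta\in C_c^\infty(\R^d)$ equal $1$ on a large ball. We apply the bound just proved to
\[
e=(1+l)^2\,\psi(y)\#\big(\eta^\alpha\zeta(\epsilon\eta)\big)\in\Sigma^{|\alpha|+4},
\]
and sum over $l$. This gives \eqref{regularity} with $D^\alpha\zeta(\epsilon D)$ in place of $D^\alpha$. The remaining part $D^\alpha(1-\zeta(\epsilon D))\one(A_\epsilon\le0)$ is $\Ord(h^\infty)$, by \eqref{Jlocal}, \eqref{Jsmooth} and interpolation.

\emph{Step 3: conclusion.} Let $k_\epsilon$ be the kernel of $\one(A_\epsilon\le0)$. By \eqref{regularity} and the Sobolev embedding, the map $y\mapsto k_\epsilon(y,\cdot)\in L^2$ is locally bounded in $C^1$. Since $k_\epsilon(y,z)=\langle k_\epsilon(y,\cdot),k_\epsilon(z,\cdot)\rangle$, the kernels are locally bounded in $C^1$. The Arzel\`a--Ascoli theorem and Step 1 show that $k_\epsilon\to K_d^{\Ai}$ locally uniformly.
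\end{proof}

\begin{proof}[Proof of Corollary \ref{bulkcor}]
Take $T>\tau$. Let $\psi(x)$ be smooth, zero near $\cS_\tau$, and equal to $1$ outside the given neighborhood. Then $H$ exceeds $\tau$ by a fixed amount on the support of $\psi$ in phase space. So the functional calculus gives $\psi J_n\approx0$. The first claim follows by \eqref{Jsmooth}, interpolation and the Sobolev embedding.

For the second claim, substitute $x=x_0+hy$. Then $\widehat H$ becomes $\Op_1(H_h(x_0+hy,\eta))$, which converges strongly to $H^{(0)}(x_0,D)$. The number $\tau$ is not an eigenvalue of the limit, since $\{\xi\mid H(x_0,\xi)=\tau\}$ has measure zero. So the spectral projections converge weakly. We finish as in Step 3 above, with \eqref{Jsmooth} in place of \eqref{regularity}.
\end{proof}

\end{document}
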